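\documentclass{amsart}

\usepackage{amssymb,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\tr}[1]{{}^t\!#1}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\osc}{osc}

\title[The exceptional set in the conjecture of Arnoux and Rauzy]{The exceptional set in the conjecture of Arnoux and Rauzy has Hausdorff dimension $3/2$}
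\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arnoux-Rauzy shifts on three letters were conjectured to be natural codings of translations of the two-dimensional torus. The conjecture has counterexamples, but it holds almost everywhere for ergodic measures of full support. We determine the Hausdorff dimension of the set of frequency vectors for which it fails. This dimension equals~$3/2$, which is less than that of the Rauzy gasket. Outside a set of dimension~$3/2$, the shift is balanced, its Rauzy fractal tiles the plane, and its spectrum is purely discrete. Conversely, weakly mixing shifts account for dimension~$3/2$ in every non-empty open subset of the gasket.
\end{abstract}

\maketitle

\section{Introduction}

Sturmian words have $n+1$ factors of length~$n$ and code rotations of the circle. Rauzy~\cite{Rau82} showed that the Tribonacci word, which has $2n+1$ factors of length~$n$, codes a translation of~$\mathbb{T}^2$. Arnoux and Rauzy~\cite{AR91} placed this word in a family of $S$-adic words of the same complexity. The family is parametrized by letter frequencies, and these range over a fractal subset of the simplex, the \emph{Rauzy gasket}~\cite{AS13}. The \emph{conjecture of Arnoux and Rauzy} asserts that all these words are natural codings of toral translations.

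The conjecture is false. Cassaigne, Ferenczi and Zamboni~\cite{CFZ00} found unbalanced Arnoux-Rauzy words, and Cassaigne, Ferenczi and Messaoudi~\cite{CFM08} found weakly mixing Arnoux-Rauzy shifts. In the opposite direction, large classes of these words are balanced \cite{BCS13,DHS13}, and Berth\'e, Steiner and Thuswaldner~\cite{BST19} proved the conjecture for almost every directive sequence, with respect to any ergodic measure of full support. Their proof combines a theory of $S$-adic Rauzy fractals with results of Avila and Delecroix~\cite{AD19} and of Berth\'e, Jolivet and Siegel~\cite{BJS12}. More flexible criteria for pure discrete spectrum were given in \cite{BST23,PFN,BMNST}. According to \cite[Remark~1.1]{BMNST}, proofs of the substitutive and $S$-adic Pisot conjectures have recently been put forward; we do not use them.

An almost everywhere statement for invariant measures does not by itself bound the geometric size of the exceptional set. The gasket is Lebesgue null, so the natural scale for this question is Hausdorff dimension. The dimension of the gasket itself is less than~$2$ by~\cite{AHS16}, is at most $1.7415$ by~\cite{PS}, and equals the affinity dimension by \cite{JLPX,Jur}.

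\subsection*{Main results}
We prove that the counterexamples to the conjecture of Arnoux and Rauzy form a set of Hausdorff dimension exactly~$3/2$ (Theorem~\ref{t:main}). The value is the same whether one asks for balancedness, for pure discrete spectrum, for a natural coding, or only for one non-trivial eigenvalue. The gasket has larger dimension, so the conjecture is true outside a set of smaller dimension.

For the upper bound, we cut the directive sequence into blocks on two letters. We show that the conjecture holds as soon as the logarithmic sizes of these blocks are bounded on average (Theorem~\ref{t:tame}). No recurrence is assumed, and no prescribed word has to occur. This matters here, because the sequences that avoid a long word are too numerous to be discarded. For the lower bound, we insert long runs of one letter between blocks that can be chosen with great freedom. The runs force weak mixing, and the blocks supply the dimension.

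The scope of these results is limited to three letters. They do not characterize the individual counterexamples, and they do not address the general $S$-adic Pisot conjecture of~\cite{BST19} or the coding of translations in higher dimension.

\subsection*{Motivation}
For interval exchanges, the almost everywhere theorems have been sharpened by estimates of the dimension of their exceptional sets; see \cite{CM20} for unique ergodicity and \cite{AL18} for weak mixing. The corresponding sets in the Rauzy gasket are of interest also for the interval exchanges and plane sections that the gasket parametrizes; see~\cite{DyHS}. Our theorem is a result of this kind in a setting where weak mixing is the exception. The mechanism behind the value $3/2$ resembles the one in Good's theorem~\cite{Goo41}, by which the numbers whose partial quotients tend to infinity form a set of dimension~$1/2$.

\section{Basic definitions and notation}

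\subsection{Arnoux-Rauzy shifts}
Let $\cA=\{1,2,3\}$. The \emph{Arnoux-Rauzy substitutions} are given by $\alpha_i(i)=i$ and $\alpha_i(j)=ji$ for $j\ne i$. For a word $w=w_0\cdots w_{n-1}$ over~$\cA$, let $\bl(w)\in\ZZ^3$ be the vector that counts its letters, let $\alpha_w=\alpha_{w_0}\cdots\alpha_{w_{n-1}}$, and let $M_w\in\mathrm{SL}_3(\ZZ)$ be the matrix with columns $\bl(\alpha_w(a))$. We set
\[
Q(w)=\max_{a\in\cA}|\alpha_w(a)|\le 2^{|w|}.
\]
We write $\be_1,\be_2,\be_3$ for the standard basis, $\one=\be_1+\be_2+\be_3$, and $\|\cdot\|$ for the maximum norm.

A sequence $\bi=(i_n)_{n\ge0}$ over $\cA$ is \emph{admissible} if every letter occurs in it infinitely often. A~\emph{run} is a maximal stretch of equal letters. Let $\sigma_{[m,n)}=\alpha_{i_m}\cdots\alpha_{i_{n-1}}$, with matrix $M_{[m,n)}$, and put
\[
h_n=\sigma_{[0,n)}(i_n),\qquad \bq^{(n)}=\tr{M}_{[0,n)}\one=\big(|\sigma_{[0,n)}(a)|\big)_{a\in\cA}.
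\]
Then
\begin{equation}\label{e:rec}
\sigma_{[0,n+1)}(i_n)=h_n,\qquad \sigma_{[0,n+1)}(a)=\sigma_{[0,n)}(a)\,h_n\quad(a\ne i_n).
\end{equation}
The \emph{Arnoux-Rauzy shift} $X_\bi\subset\cA^\ZZ$ consists of the words all of whose factors occur in some $\sigma_{[0,n)}(a)$. All shift maps are denoted by~$\Sigma$. The system $(X_\bi,\Sigma)$ is minimal of complexity $2n+1$~\cite{AR91}, and it has a unique invariant probability measure~$\mu$~\cite{Bos84}. Put $X_n=X_{\Sigma^n\bi}$. By compactness, the elements of $X_n$ are exactly the shifts of the words $\alpha_{i_n}(x)$ with $x\in X_{n+1}$.

\subsection{The Rauzy gasket}
For admissible~$\bi$, the cones $M_{[0,n)}\RR_{\ge0}^3$ decrease to the ray spanned by the letter frequency vector $\bu=\bu(\bi)$ of $X_\bi$; see \cite{AS13,DHS13}. With $\bu^{(n)}=\bu(\Sigma^n\bi)$ we have
\begin{equation}\label{e:u}
M_{[0,n)}\bu^{(n)}=\langle\bq^{(n)},\bu^{(n)}\rangle\,\bu,\qquad u^{(n)}_{i_n}>1/2.
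\end{equation}
In particular, $\bu$ determines~$\bi$. Let $\cG^\circ$ be the set of all vectors $\bu(\bi)$. Its closure $\cG$ is the \emph{Rauzy gasket}, and $\cG\setminus\cG^\circ$ lies in a countable union of segments~\cite{AS13}.

Let $s_1\ge s_2\ge s_3$ be the singular values of a matrix $M\in\mathrm{SL}_3(\RR)$. For $1\le s\le2$, put
\[
\Phi^s(M)=\frac{s_2}{s_1}\Big(\frac{s_3}{s_1}\Big)^{s-1}=s_2^{2-s}s_1^{1-2s}.
\]
The following part of the dimension formula for $\cG$ is needed only for the inequality $\dim_H\cG>3/2$.

\begin{proposition}[\cite{JLPX,Jur}]\label{p:affinity}
If $1\le s\le 2$ and $\sum_{w\in\cA^*}\Phi^s(M_w)=\infty$, then $\dim_H\cG\ge s$.
\end{proposition}

\subsection{Balance, Rauzy fractals, and natural codings}
Let $\pi_n\bv=\bv-\langle\one,\bv\rangle\bu^{(n)}$ be the projection along $\bu^{(n)}$ onto the plane~$\one^\bot$, and let $\pi=\pi_0$. Note that $\|\pi_n\bv\|\le4\|\bv\|$. The shift $X_\bi$ is \emph{balanced} if $\pi\bl(w)$ is bounded over its factors~$w$. In that case, the Gottschalk-Hedlund theorem~\cite{GH55} gives a continuous map $\varphi:X_\bi\to\one^\bot$ with
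\begin{equation}\label{e:phi}
\varphi(\Sigma x)=\varphi(x)+\pi\be_{x_0}.
\end{equation}
The compact sets $\cR(a)=\varphi(\{x:x_0=a\})$ are, up to a common translation, the subtiles of the \emph{Rauzy fractal} of~$\bi$. Let $\Lambda=\ZZ^3\cap\one^\bot$, and let $T$ be the translation by $\pi\be_1$ on $\one^\bot/\Lambda$. In the basis $\be_1-\be_2$, $\be_1-\be_3$ of~$\Lambda$, this is the translation by $(u_2,u_3)$ on~$\mathbb{T}^2$. The reduction $\overline\varphi$ of $\varphi$ modulo $\Lambda$ satisfies $\overline\varphi\circ\Sigma=T\circ\overline\varphi$.

\begin{definition}
An admissible sequence $\bi$ is \emph{regular} if the following conditions hold.
\begin{enumerate}
\item[(a)] The shift $X_\bi$ is balanced.
\item[(b)] The tiles $\cR(a)+\bv$, with $a\in\cA$ and $\bv\in\Lambda$, cover $\one^\bot$ and overlap only in a null set. Each tile is the closure of its interior, and its boundary is a null set.
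\item[(c)] The translation $T$ is minimal, and $\overline\varphi$ is a measurable conjugacy from $(X_\bi,\Sigma,\mu)$ to~$T$.
\end{enumerate}
\end{definition}

For regular~$\bi$, the spectrum of $X_\bi$ is purely discrete. By~\eqref{e:phi}, each word of $X_\bi$ then codes an orbit of $T$ with respect to the pieces $\cR(a)$ of a fundamental domain, and $T$ acts on each piece by a translation. Thus $X_\bi$ is a \emph{natural coding} of~$T$. By (a), the pieces are bounded remainder sets.

\subsection{Geometric finiteness}
We use one combinatorial result from the literature. It is the geometric finiteness property of \cite[Proposition~9.2]{BST19}, which rests on \cite[Theorem~4.7]{BJS12}. We state it without the formalism of dual substitutions.

\begin{proposition}[\cite{BJS12,BST19}]\label{p:finite}
Let $\bi$ be admissible and $R>0$. For all sufficiently large~$N$, the following holds. If $\by\in\ZZ^3$ and $a\in\cA$ satisfy $\|\by\|\le R$ and $0\le\langle\bq^{(N)},\by\rangle<q^{(N)}_a$, then $M_{[0,N)}\by=\bl(p)$ for some prefix $p$ of $\sigma_{[0,N)}(a)$.
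\end{proposition}

\subsection{Blocks and tame sequences}
Factor an admissible sequence as $\bi=b_0b_1b_2\cdots$, where $b_j$ is the longest prefix of $b_jb_{j+1}\cdots$ that contains only two distinct letters. We call the words $b_j$ the \emph{blocks} of~$\bi$. The block $b_{j+1}$ begins with the letter that is missing from~$b_j$. Put
\[
N_j=|b_0\cdots b_{j-1}|,\qquad \ell_j=\log Q(b_j).
\]
Applying \eqref{e:rec} to the missing letter shows that $|b_j|\le Q(b_j)$.

For $L>0$, let $\cK_L$ be the set of admissible sequences with $\ell_0+\dots+\ell_{r-1}\le Lr$ for all $r\ge1$. It is compact, since on $\cK_L$ the first $r$ blocks are determined by a prefix of bounded length. A~sequence is \emph{tame} if it belongs to some~$\cK_L$.

\section{Main results}

\subsection{The exceptional set}
Define
\[
\mathcal{E}=\{\bu(\bi):\bi\text{ is not regular}\},\qquad
\mathcal{W}=\{\bu(\bi):(X_\bi,\Sigma,\mu)\text{ is weakly mixing}\}.
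\]
If $X_\bi$ is balanced, then the first coordinate of $\varphi$ modulo~$1$ yields an eigenfunction with eigenvalue $e^{-2\pi iu_1}\ne1$. Weakly mixing shifts are therefore unbalanced, and $\mathcal{W}\subset\mathcal{E}$.

\begin{theorem}\label{t:main}
For every non-empty relatively open subset $U$ of the Rauzy gasket,
\[
\dim_H(\mathcal{W}\cap U)=\dim_H(\mathcal{E}\cap U)=\frac32<\dim_H\cG.
\]
\end{theorem}

Each of the sets in the next statement lies between $\mathcal{W}$ and~$\mathcal{E}$.

\begin{corollary}
For each of the following properties, the frequency vectors of the Arnoux-Rauzy shifts that lack it form a set of Hausdorff dimension~$3/2$:
\begin{enumerate}
\item[(i)] being a natural coding of a translation of~$\mathbb{T}^2$;
\item[(ii)] having pure discrete spectrum;
\item[(iii)] being balanced;
\item[(iv)] having a non-trivial continuous eigenvalue;
\item[(v)] having a non-trivial measurable eigenvalue.
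\end{enumerate}
\end{corollary}

In particular, the conjecture of Arnoux and Rauzy holds $\nu$-almost everywhere for every measure $\nu$ on $\cG$ that gives mass $O(r^s)$ to balls of radius~$r$, for some $s>3/2$. No invariance of $\nu$ is required.

\subsection{A sufficient condition for regularity}
The upper bound in Theorem~\ref{t:main} relies on the following criterion.

\begin{theorem}\label{t:tame}
Every tame sequence is regular.
\end{theorem}

The closest earlier statements are \cite[Theorem~3.1]{BST19}, which requires a recurrent directive sequence, and the criterion of Pytheas Fogg and No\^us~\cite{PFN}, which replaces recurrence by a uniform interior point condition along a subsequence. We prove Theorem~\ref{t:tame} in Sections~\ref{s:conv} and~\ref{s:tiling}. The weakly mixing shifts are constructed in Section~\ref{s:wm}, and the dimensions are computed in Section~\ref{s:dim}.

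\section{Convergence properties}\label{s:conv}

In this section we show that the sequences in $\cK_L$ are uniformly balanced. The non-expansion of Arnoux-Rauzy matrices and its use for balancedness go back to \cite{AD19,DHS13}. We give the short arguments in the form that we need.

\subsection{Lengths and oscillation}

\begin{lemma}\label{l:length}
For every word~$w$, the three numbers $|\alpha_w(a)|$ satisfy the triangle inequalities. If $w$ does not end with the letter~$k$, then $|\alpha_w(k)|\ge Q(w)/2$.
\end{lemma}

\begin{proof}
Appending $i$ to $w$ changes the lengths $(q_i,q_j,q_k)$ to $(q_i,q_j+q_i,q_k+q_i)$. This preserves the triangle inequalities and makes the $i$-th length the smallest one. So if $w$ ends with $i\ne k$, then $q_i\le q_k$ and $q_j\le q_i+q_k\le2q_k$.
\end{proof}

For $\xi\in\RR^3$, let $\osc\xi=\max_a\xi_a-\min_a\xi_a$.

\begin{lemma}\label{l:osc}
\begin{enumerate}
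\item[(i)] If $\xi$ is orthogonal to a non-zero vector of $M_w\RR^3_{\ge0}$, then
\[
\|\tr{M}_w\xi\|\le\osc\tr{M}_w\xi\le\osc\xi.
\]
\item[(ii)] Let $\bi$ be admissible, $\xi\perp\bu$, and $\xi^{(m)}=\tr{M}_{[0,m)}\xi$. Suppose that all letters occur in $i_n\cdots i_{n'}$, and that all coordinates of $\bu^{(n)},\dots,\bu^{(n')}$ are at least~$\eta$. Then
\[
\osc\xi^{(n'+1)}\le(1-\eta/2)\osc\xi^{(n)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Up to the addition of $\xi_i\one$, the vector $\tr{M}_i\xi$ arises from $\xi$ by replacing the $i$-th coordinate with~$0$. If $\xi$ is orthogonal to a non-zero non-negative vector, then $0$ lies between its smallest and its largest coordinate. This gives (i) by induction.

For (ii), put $t^{(m)}=\xi^{(m)}-\sum_{k=n}^{m-1}\xi^{(k)}_{i_k}\one$. Since $\xi^{(m)}\perp\bu^{(m)}$, the vector $t^{(m+1)}$ arises from $t^{(m)}$ by replacing the $i_m$-th coordinate with the mean $\langle t^{(m)},\bu^{(m)}\rangle$. The largest coordinate never increases, and the smallest never decreases. Let $\delta=\osc t^{(n)}$. We may assume that $\osc t^{(m)}\ge\delta/2$ for $n\le m\le n'$, since otherwise we are done. Each new coordinate is then at most $\max_at^{(n)}_a-\eta\delta/2$. By time $n'+1$, every coordinate has been replaced.
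\end{proof}

The $a$-th coordinate of $\pi\bv$ is $\langle\be_a-u_a\one,\bv\rangle$. Hence the numbers
\[
\varepsilon_n=\max_{a\in\cA}\,\osc\tr{M}_{[0,n)}(\be_a-u_a\one)
\]
are non-increasing and satisfy
\begin{equation}\label{e:eps}
\|\pi M_{[0,n)}\be_b\|\le\varepsilon_n\le1\qquad(b\in\cA).
\end{equation}

\subsection{Uniform balancedness}

\begin{proposition}\label{p:balance}
For each $L>0$ there are constants $B(L),\eta(L)>0$ with the following property. If $\bi\in\cK_L$, then $\varepsilon_n\to0$, the coordinates of $\bu$ are rationally independent and at least~$\eta(L)$, and $\|\pi\bl(w)\|\le B(L)$ for all factors $w$ of~$X_\bi$.
\end{proposition}

\begin{proof}
Suppose that $\ell_j+\ell_{j+1}\le4L$, so that $N_{j+2}-N_j\le H:=2e^{4L}$. Let $N_j\le m\le N_{j+1}$. Every letter $a$ equals $i_{m'}$ for some $m'\in[m,N_{j+2}]$. The matrix $M_{[m,m')}$ has positive diagonal and column sums at most~$2^H$, so \eqref{e:u} gives $u^{(m)}_a\ge\eta(L):=2^{-H-1}$. This applies in particular to $j=m=0$. By Lemma~\ref{l:osc},
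\[
\varepsilon_{N_{j+2}}\le(1-\eta(L)/2)\,\varepsilon_{N_j}.
\]
The assumption $\ell_j+\ell_{j+1}\le4L$ holds for at least half of the indices $j=0,2,\dots,2r-2$. Therefore $\varepsilon_{N_j}\le C\varrho^j$, where $C$ and $\varrho<1$ depend only on~$L$.

If $\bz\in\ZZ^3$ is orthogonal to~$\bu$, then $\bz=\sum_az_a(\be_a-u_a\one)$. So the integer vectors $\tr{M}_{[0,n)}\bz$ tend to zero, and $\bz=\mathbf{0}$.

Consider a run of length $k$ that starts at~$n$, and a letter $a\ne i_n$. By~\eqref{e:rec}, we have $k\,\bl(h_n)=M_{[0,n+k)}\be_a-M_{[0,n)}\be_a$. Hence the run contributes at most $2\varepsilon_n$ to the sum $S=\sum_m\|\pi\bl(h_m)\|$. In a word on two letters, any two consecutive runs at least double the smaller of the lengths of the images of these letters. Thus $b_j$ has at most $2+3\ell_j\le2+3L(j+1)$ runs, and
\[
S\le\sum_{j\ge0}2C\varrho^j\big(2+3L(j+1)\big).
\]
By \eqref{e:rec} and induction, each proper suffix $v$ of $\sigma_{[0,n)}(a)$ satisfies $\bl(v)=\sum_{m\in I}\bl(h_m)$ for some $I\subset[0,n)$. For a factor~$w$, the vector $\bl(w)$ is the difference of the vectors of two suffixes. This gives $\|\pi\bl(w)\|\le2(S+1)$.
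\end{proof}

The next lemma is a standard rising sun argument.

\begin{lemma}\label{l:sun}
If $\bi\in\cK_L$ and $r\ge1$, then $\Sigma^{N_j}\bi\in\cK_{2L}$ for some $j\in[r,2r]$.
\end{lemma}

\begin{proof}
The function $g(j)=\ell_0+\dots+\ell_{j-1}-2Lj$ satisfies $-2Lj\le g(j)\le-Lj$. Its maximum on $[r,\infty)$ is therefore attained at some $j\le2r$. The inequalities $g(j+k)\le g(j)$ say that $\Sigma^{N_j}\bi\in\cK_{2L}$.
\end{proof}

\section{Tilings and coincidences}\label{s:tiling}

Throughout this section, $\bi\in\cK_L$. The map $\varphi$ exists by Proposition~\ref{p:balance}. Let $\mathcal{O}\subset\one^\bot$ be the set of points that lie in $\cR(a)+\bv$ for at least two pairs $(a,\bv)\in\cA\times\Lambda$. It is closed, because the family of tiles is locally finite. Our goal is to show that $\mathcal{O}$ is a null set. We work with broken lines, in the spirit of the strands of~\cite{BK06}.

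\subsection{Broken lines and their intercepts}
A \emph{line of level $n$} is a bi-infinite path $(\bv_k)_{k\in\ZZ}$ in~$\ZZ^3$, taken up to a shift of the index, such that $\bv_{k+1}-\bv_k=\be_{x_k}$ for some $x\in X_n$. For $m\le n$, its \emph{image} of level $m$ is the line that visits the points $M_{[m,n)}\bv_k$ and spells the words $\sigma_{[m,n)}(x_k)$ between them. Since the matrices are unimodular, every line of level $m$ is the image of a line of level~$n$.

The \emph{intercept} of a line of level $n$ is
\[
\varphi\big(\sigma_{[0,n)}(\Sigma^kx)\big)-\pi M_{[0,n)}\bv_k.
\]
By~\eqref{e:phi}, it does not depend on~$k$, and a line has the same intercept as its images. A line of level~$0$ has exactly one edge that starts in~$\one^\bot$; we call it the \emph{central edge}. A point $\bz$ belongs to $\cR(a)-\bv$ if and only if some line of level $0$ with intercept $\bz$ has its central edge from $\bv$ to $\bv+\be_a$. Consequently, $\bz\notin\mathcal{O}$ if all such lines have the same central edge.

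Let $\BB(r)=\{\bz\in\one^\bot:\|\bz\|\le r\}$, and let $P_n$ be the restriction of $\pi M_{[0,n)}$ to~$\one^\bot$. It is an automorphism of~$\one^\bot$ with $\pi M_{[0,n)}=P_n\pi_n$. By~\eqref{e:eps}, we have $P_n\to0$. Fix a word $x^{(n)}\in X_n$ for each~$n$, and put $\mathbf{c}_n=\varphi(\sigma_{[0,n)}(x^{(n)}))$.

\begin{lemma}\label{l:tube}
Suppose that $\Sigma^n\bi\in\cK_{4L}$. If a line of level $n$ has its intercept in $\mathbf{c}_n+P_n\BB(1)$, then each of its vertices $\bv$ satisfies $\|\pi_n\bv\|\le B(4L)+1$.
\end{lemma}

\begin{proof}
By \eqref{e:phi} and Proposition~\ref{p:balance}, we have $\varphi(\sigma_{[0,n)}(x))\in\mathbf{c}_n+P_n\BB(B(4L))$ for all $x$ in the forward orbit of~$x^{(n)}$. By minimality and continuity, this holds for all $x\in X_n$. The claim now follows from the definition of the intercept.
\end{proof}

\subsection{Coincidences at infinitely many levels}

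\begin{lemma}\label{l:coinc}
There are $\delta\in(0,1]$, a word $w$ that contains all three letters, and infinitely many $n$ with the following property. For some $\mathbf{d}_n\in\one^\bot$, every line of level $n$ with intercept in $P_n(\mathbf{d}_n+\BB(\delta))$ contains the path from $-\bl(w)$ to $\mathbf{0}$ that spells~$w$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:sun} and compactness, there is an infinite set $\mathcal{N}$ of integers such that the sequences $\Sigma^n\bi$, $n\in\mathcal{N}$, lie in $\cK_{2L}$ and converge to some $\bi'\in\cK_{2L}$. We mark the objects attached to $\bi'$ with a prime. Choose $k$ such that $i'_0\cdots i'_{k-1}$ contains all letters. Then $w=h'_{k-1}$ contains all letters, and it is a suffix of $\sigma'_{[0,k)}(a)$ for each~$a$.

Put $B=B(4L)$, $\eta=\eta(4L)$, and $R=B+1+(3B+4)/\eta$. Choose $r$ so large that the conclusion of Proposition~\ref{p:finite}, for the sequence $\Sigma^k\bi'$ and the radius~$R$, holds for all $N\ge N'_r-k$. For large $n\in\mathcal{N}$, the sequences $\Sigma^n\bi$ and $\bi'$ share their first $2r$ blocks. We apply Lemma~\ref{l:sun} to $\Sigma^n\bi$ and pass to an infinite subset of~$\mathcal{N}$. This gives an integer $m\ge N'_r$ such that
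\[
i_n\cdots i_{n+m-1}=i'_0\cdots i'_{m-1}\quad\text{and}\quad\Sigma^{n+m}\bi\in\cK_{4L}\qquad(n\in\mathcal{N}).
\]

Let $n\in\mathcal{N}$, and consider a line of level $n$ with intercept in $\mathbf{c}_{n+m}+P_{n+m}\BB(1)$. It is the image of a line of level $n+m$. Put $\bq=\tr{M}'_{[k,m)}\one$. The line of level $n+m$ has an edge from $-\by$ to $-\by+\be_a$ with $0\le\langle\bq,\by\rangle<q_a$. Write $\by=\pi_{n+m}\by+t\bu^{(n+m)}$. Lemma~\ref{l:tube} gives $\|\pi_{n+m}\by\|\le B+1$, and hence
\[
|t|\,\eta\,\|\bq\|\le|t|\,\langle\bq,\bu^{(n+m)}\rangle\le\|\bq\|+3(B+1)\|\bq\|.
\]
Thus $\|\by\|\le R$. By Proposition~\ref{p:finite}, the image of this edge at level $n+k$ passes through~$\mathbf{0}$. The line of level $n$ therefore arrives at $\mathbf{0}$ along a path that spells~$w$.

Finally, the inverse of $P_n^{-1}P_{n+m}$ is the restriction of $\pi_{n+m}(M'_{[0,m)})^{-1}$ to~$\one^\bot$, whose norm is bounded independently of~$n$. So $P_{n+m}\BB(1)\supset P_n\BB(\delta)$ for a fixed $\delta>0$, and we take $\mathbf{d}_n=P_n^{-1}\mathbf{c}_{n+m}$.
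\end{proof}

\begin{proposition}\label{p:null}
The set $\mathcal{O}$ has Lebesgue measure zero.
\end{proposition}

\begin{proof}
Take $n$ as in Lemma~\ref{l:coinc}, and let $\bv\in\ZZ^3$ satisfy
\begin{equation}\label{e:v}
0<\langle\bq^{(n)},\bv\rangle\le\langle\bq^{(n)},\one\rangle.
\end{equation}
Translating a line of level $n$ by $\bv$ subtracts $P_n\pi_n\bv$ from its intercept. So all lines of level $n$ with intercept in
\begin{equation}\label{e:hole}
P_n\big(\mathbf{d}_n-\pi_n\bv+\BB(\delta)\big)
\end{equation}
share a path from $\bv-\bl(w)$ to~$\bv$. As $w$ contains all letters, \eqref{e:v} shows that the image of this path at level $0$ starts at a point with coordinate sum at most $0$ and ends at a point with positive coordinate sum. It thus contains the central edge. Hence the set \eqref{e:hole} does not meet~$\mathcal{O}$.

Let $\bz\in\one^\bot$. Choose $\by\in\RR^3$ with $\pi_n\by=\mathbf{d}_n-P_n^{-1}\bz$ and $\langle\bq^{(n)},\by\rangle=0$, and put $v_a=\lfloor y_a\rfloor+1$. Then $\bv$ satisfies~\eqref{e:v}, and $\|\pi_n(\bv-\by)\|\le4$. The set \eqref{e:hole} is therefore contained in $\bz+P_n\BB(5)$. It follows that the average of the indicator function $\chi_{\mathcal{O}}$ over $\bz+P_n\BB(5)$ is at most $1-\delta^2/25$, for every~$\bz$.

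Since $P_n\to0$ and translation is continuous in $L^1_{\mathrm{loc}}$, these averages converge to $\chi_{\mathcal{O}}$ in $L^1_{\mathrm{loc}}$, however eccentric the sets $P_n\BB(5)$ may be. Thus $\chi_{\mathcal{O}}\le1-\delta^2/25$ almost everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{t:tame}}
By Proposition~\ref{p:balance}, the shift is balanced and $T$ is minimal. Hence $\overline\varphi$ is onto and sends $\mu$ to the Haar measure. In particular, the tiles cover~$\one^\bot$. Their overlaps are null by Proposition~\ref{p:null}. In a locally finite covering by closed sets, each boundary point of a tile lies in another tile, so the boundaries are contained in~$\mathcal{O}$.

A non-empty open subset of $\{x:x_0=a\}$ has positive $\mu$-measure. Its image under $\varphi$ therefore contains a point outside~$\mathcal{O}$, which is an interior point of~$\cR(a)$. By continuity, $\cR(a)$ is the closure of its interior.

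If $\overline\varphi(x)=\overline\varphi(x')$ and $x_k\ne x'_k$, then $T^k\overline\varphi(x)\in\mathcal{O}/\Lambda$. So $\overline\varphi$ is injective over the complement of the null set $\bigcup_{k\in\ZZ}T^{-k}(\mathcal{O}/\Lambda)$, and it is a measurable conjugacy. \qed

\section{Weakly mixing Arnoux-Rauzy shifts}\label{s:wm}

\subsection{A necessary condition for eigenvalues}
The following lemma is an analogue of Veech's criterion~\cite{Vee84}. For Arnoux-Rauzy shifts, the estimate~\eqref{e:run} and its use in proving weak mixing are due to Cassaigne, Ferenczi and Messaoudi~\cite{CFM08}. We include a proof.

\begin{lemma}\label{l:veech}
Let $\bi$ be admissible, and let $e^{2\pi it}$ be an eigenvalue of $(X_\bi,\Sigma,\mu)$. Then there is $\bz\in\ZZ^3$ such that $\rho=t\one-\bz$ satisfies $\rho\perp\bu$ and $\tr{M}_{[0,n)}\rho\to\mathbf{0}$.
\end{lemma}

\begin{proof}
Write $|s|_\ZZ$ for the distance from $s$ to~$\ZZ$. Consider a run of the letter $i$ that starts at $n$ and has length~$K$. We first show that
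\begin{equation}\label{e:run}
K\,\big|t|h_n|\big|_\ZZ\to0
\end{equation}
as $n$ tends to infinity through the starting points of runs.

Let $x\in X_n$. In $\sigma_{[0,n)}(x)$, the image of each letter of $x$ is preceded by $h_0h_1\cdots h_{n-1}$. This follows by induction, because all images under $\alpha_{i_m}$ end with~$i_m$. For large~$n$, there is a last index $m<n$ with $i_m=i$, and \eqref{e:rec} gives $h_n=h_m\cdots h_{n-1}$. So the image of each letter is preceded by a copy of~$h_n$.

Every run of $i$ in $x$ has length at least~$K$. For $1\le k\le\lceil K/2\rceil$, at least half of the images of the letters of such a run are thus preceded by~$h_n^k$. By \eqref{e:u} and Lemma~\ref{l:length}, the images of the letter $i$ fill a proportion $u_i^{(n)}q_i^{(n)}/\langle\bq^{(n)},\bu^{(n)}\rangle\ge1/4$ of $\sigma_{[0,n)}(x)$. Let $g$ be a function on $X_\bi$ that depends on finitely many coordinates. Since $|h_n|\to\infty$, unique ergodicity gives
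\[
\mu\big\{g=g\circ\Sigma^{-k|h_n|}\big\}\ge1/9\qquad(1\le k\le\lceil K/2\rceil)
\]
for large~$n$. If $f$ is an eigenfunction of modulus one, it follows that $|e^{2\pi itk|h_n|}-1|\le18\|f-g\|_{L^1}$. The right-hand side can be made arbitrarily small. If $|ks|_\ZZ<1/4$ for $1\le k\le k_0$, then $|k_0s|_\ZZ=k_0|s|_\ZZ$. This proves~\eqref{e:run}.

Next we show that $t\bq^{(n)}\to\mathbf{0}$ modulo~$\ZZ^3$. By \eqref{e:rec} and~\eqref{e:run}, it suffices to treat starting points $n$ of runs. Let $b=i_{n-1}$, $c=i_n$, and let $a$ be the third letter. The coordinates $q_b^{(n)}=|h_{n-1}|$ and $q_c^{(n)}=|h_n|$ are covered by~\eqref{e:run}. Let $n'>n$ be the next occurrence of~$a$, and let $n''\ge n$ be the starting point of the run that precedes it. The coordinates of $\bq^{(n')}$ are
\[
|h_{n'}|,\qquad|h_{n''}|,\qquad|h_{n''-1}|+(n'-n'')|h_{n''}|,
\]
so all three are covered by~\eqref{e:run}. The quantity $q_a^{(m)}-q_b^{(m)}-q_c^{(m)}$ is constant for $n\le m\le n'$. This settles the coordinate $q_a^{(n)}$.

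Let $\bz^{(n)}$ be an integer vector nearest to $t\bq^{(n)}$. The integer vectors $\bz^{(n+1)}-\tr{M}_{i_n}\bz^{(n)}$ tend to zero. So there is $\bz\in\ZZ^3$ with $\bz^{(n)}=\tr{M}_{[0,n)}\bz$ for all large~$n$. Then $\tr{M}_{[0,n)}\rho\to\mathbf{0}$, and \eqref{e:u} gives $\rho\perp\bu$.
\end{proof}

\subsection{A family of directive sequences}\label{s:family}
Let $(a_j,c_j)=(3,1)$ for even~$j$, and $(a_j,c_j)=(1,3)$ for odd~$j$. The \emph{$j$-coordinates} of a vector $\by\in\RR^3$ are
\[
X=y_2+y_{a_j},\qquad Y=y_1+y_3,\qquad Z=y_{a_j}.
\]
In these coordinates, $M_2$ and $M_{c_j}$ fix~$Z$, and they act on $(X,Y)$ by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, respectively. A~vector with $(j{+}1)$-coordinates $(X',Y',Z')$ has $j$-coordinates $(X'+Y'-2Z',Y',Y'-Z')$.

Let $\mathcal{F}$ be the set of reduced fractions in $[1/3,2/3]$. For $p/q\in\mathcal{F}$, define integers $p',q'$ by $pq'-p'q=1$ and $0<q'\le q$. There is a unique word $v_j(p/q)$ over $\{2,c_j\}$ whose matrix acts on $(X,Y)$ by $\left(\begin{smallmatrix}p&p'\\q&q'\end{smallmatrix}\right)$. It begins and ends with~$c_j$, because $p<q$ and $q'\le q$.

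Given a word~$W$, fractions $p_j/q_j\in\mathcal{F}$, and integers $K_j\ge100$, we consider the admissible sequence
\begin{equation}\label{e:family}
\bi=W\;v_0(p_0/q_0)\,2^{K_0}\;v_1(p_1/q_1)\,2^{K_1}\cdots,
\end{equation}
where $2^K$ stands for $K$ copies of the letter~$2$. Let $n_j$ be the position at which $v_j(p_j/q_j)$ starts. The matrix $M_{[n_j,n_{j+1})}$ sends the vector with $(j{+}1)$-coordinates $(X',Y',Z')$ to the vector with $j$-coordinates
\begin{equation}\label{e:linear}
\big(p_j\widetilde X+p_j'Y',\ q_j\widetilde X+q_j'Y',\ Y'-Z'\big),\qquad\widetilde X=X'+(K_j+1)Y'-2Z'.
\end{equation}
In the charts $(x,z)=(X/Y,Z/Y)$, and with the index $j$ dropped, this map reads
\begin{equation}\label{e:F}
F(x',z')=\Big(\frac pq-\frac1{qD},\ \frac{1-z'}{D}\Big),\qquad D=q(x'+K+1-2z')+q'.
\end{equation}
On the rectangle $\cD=[1/4,3/4]\times[0,1/8]$ we have
\begin{equation}\label{e:D}
qK\le D\le q(K+3).
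\end{equation}
Hence $F(\cD)\subset\cD$. The points of $\cD$ represent non-negative vectors, so the point $(x_j,z_j)$ that represents $\bu^{(n_j)}$ lies in~$\cD$.

Let $D_j$ be the value of $D$ at $(x_{j+1},z_{j+1})$, and put $\Delta_j=D_0\cdots D_{j-1}$. Let $\by_j$ be the vector with $j$-coordinates $(x_j,1,z_j)$. Then $M_{[n_j,n_{j+1})}\by_{j+1}=D_j\by_j$. The entries of $\by_j$ lie in $[0,1]$, and two of them are at least~$1/8$. Lemma~\ref{l:length} therefore gives
\begin{equation}\label{e:q}
\tfrac18\|\bq^{(n_j)}\|\le\langle\bq^{(n_j)},\by_j\rangle=\Delta_j\langle\bq^{(n_0)},\by_0\rangle\le3\|\bq^{(n_j)}\|.
\end{equation}

For $\xi\perp\bu$, write the linear form $\tr{M}_{[0,n_j)}\xi$ in $j$-coordinates as $\beta_jX+\gamma_jY+\zeta_jZ$. It vanishes at~$\by_j$, so $\gamma_j=-\beta_jx_j-\zeta_jz_j$, and its norm is comparable to $|\beta_j|+|\zeta_j|$. By~\eqref{e:linear}, we have $\beta_{j+1}=p_j\beta_j+q_j\gamma_j$. Using $p_j-q_jx_j=1/D_j$, we obtain
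\begin{equation}\label{e:bz}
\beta_{j+1}=\beta_j/D_j-q_jz_j\zeta_j,\qquad\zeta_{j+1}=-\zeta_j-2\beta_{j+1}.
\end{equation}
This linear recursion has determinant $-1/D_j$. Both $1/D_j$ and $q_jz_j$ are at most $1/K_j$. Hence
\begin{equation}\label{e:cone}
|\beta_j|\le|\zeta_j|\quad\Longrightarrow\quad|\zeta_{j+1}|\ge(1-4/K_j)|\zeta_j|\ \text{ and }\ |\beta_{j+1}|\le\tfrac12|\zeta_{j+1}|.
\end{equation}
We let $\xi^*\perp\bu$ be the vector with $(\beta_0^*,\zeta_0^*)=(0,1)$.

\begin{proposition}\label{p:wm}
If $\sum_j1/K_j<\infty$, then the shift directed by \eqref{e:family} is weakly mixing, for every choice of $W$ and of the fractions $p_j/q_j$.
\end{proposition}

\begin{proof}
Let $e^{2\pi it}$ be an eigenvalue, and let $\rho=t\one-\bz$ be given by Lemma~\ref{l:veech}. Let $(\beta_j,\zeta_j)$ be the solution of \eqref{e:bz} that belongs to~$\rho$. It tends to zero, while $\prod_j(1-4/K_j)>0$. So \eqref{e:cone} forces $|\zeta_j|\le|\beta_j|$ for all~$j$. Again by~\eqref{e:cone}, we have $|\beta_j^*|\le|\zeta_j^*|/2$ and $\inf_j|\zeta_j^*|>0$. Therefore
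\[
\tfrac12|\beta_j\zeta_j^*|\le|\beta_j\zeta_j^*-\zeta_j\beta_j^*|=|\beta_0|/\Delta_j,
\]
which gives $\|\tr{M}_{[0,n_j)}\rho\|=O(1/\Delta_j)$.

The cross product $\bv=\one\times\rho=\bz\times\one$ is an integer vector. By~\eqref{e:q}, the integer vectors
\[
M_{[0,n_j)}^{-1}\bv=\bq^{(n_j)}\times\tr{M}_{[0,n_j)}\rho
\]
are bounded. Let $(X_j,Y_j,Z_j)$ be their $j$-coordinates, and let $\widetilde X_j=X_{j+1}+(K_j+1)Y_{j+1}-2Z_{j+1}$. By~\eqref{e:linear}, we have $Y_j=q_j\widetilde X_j+q_j'Y_{j+1}$, so $|\widetilde X_j|\le|Y_j|+|Y_{j+1}|$ is bounded. Since $K_j\to\infty$, this forces $Y_j=0$ for all large~$j$. For all large~$j$, we then get successively $\widetilde X_j=0$, $X_j=0$, and $Z_{j+1}=0$.

Thus $\bv=\mathbf{0}$, and $\rho$ is a multiple of~$\one$. As $\rho\perp\bu$, we conclude that $\rho=\mathbf{0}$ and $t\in\ZZ$.
\end{proof}

\section{Hausdorff dimension}\label{s:dim}

In this section, $C$ denotes positive constants whose value may change from line to line.

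\subsection{The upper bound}
We cover thin triangles by squares, as in Falconer's bound for self-affine sets~\cite{Fal88}.

\begin{proposition}\label{p:upper}
The set $\{\bu(\bi):\bi\text{ is admissible and not tame}\}$ has Hausdorff dimension at most~$3/2$.
\end{proposition}

\begin{proof}
Let $s=3/2+\varepsilon$ with $0<\varepsilon<1/2$. Fix initial blocks $b_0,\dots,b_{r-1}$, put $W=b_0\cdots b_{r-1}$, and let $k$ be the letter missing from~$b_{r-1}$. The corresponding frequency vectors lie in the triangle with vertices $M_W\by/\langle\one,M_W\by\rangle$, where $\by$ runs through the columns of~$M_k$. By Lemma~\ref{l:length}, the three denominators are at least $Q(W)/2$. By unimodularity, the triangle has area $A\le CQ(W)^{-3}$. By~\eqref{e:eps}, it has diameter $d\le CQ(W)^{-1}$. It is contained in a rectangle with sides $d$ and $h=2A/d\le d$, hence in at most $2d/h$ squares of side~$h$. The sum of the $s$-th powers of their sides is at most
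\begin{equation}\label{e:cost}
2dh^{s-1}=2d^{2-s}(2A)^{s-1}\le CQ(W)^{1-2s}=CQ(W)^{-2-2\varepsilon}.
\end{equation}

The next block $b_r$ begins with~$k$, so at least half of the letters of each word $\alpha_{b_r}(a)$ are equal to~$k$. Lemma~\ref{l:length} gives $Q(Wb_r)\ge Q(W)Q(b_r)/4$. By induction,
\[
Q(W)\ge4^{-r}\prod_{j<r}Q(b_j).
\]
A word $b$ over two given letters is determined by the lengths of the images of these letters under~$\alpha_b$, through the subtractive Euclidean algorithm. So at most $3N^2$ blocks satisfy $Q(b)\le N$, and the sum $S=\sum_bQ(b)^{-2-\varepsilon}$ over all possible blocks is finite.

Choose $L>\log4$ such that $64Se^{-\varepsilon L}\le1/2$. If $\bi$ is not tame, then $\prod_{j<r}Q(b_j)>e^{Lr}$ for infinitely many~$r$. For a given~$r$, the sum of \eqref{e:cost} over all choices of blocks with this property is at most $C\,64^re^{-\varepsilon Lr}S^r\le C2^{-r}$. Summing over $r\ge r_0$ and letting $r_0\to\infty$, we see that our set has $s$-dimensional Hausdorff measure zero.
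\end{proof}

\subsection{The lower bound}
Take $K_j=(j+10)^2$ and $L_j=2^{j+10}$, and let $\mathcal{F}_j$ be the set of $p/q\in\mathcal{F}$ with $L_j\le q\le2L_j$. The usual count of coprime pairs gives $\#\mathcal{F}_j\ge L_j^2/C$. Distinct elements of $\mathcal{F}_j$ are at distance at least $(2L_j)^{-2}$. Hence
\begin{equation}\label{e:farey}
\#(\mathcal{F}_j\cap I)\le C\big(|I|+L_j^{-2}\big)\,\#\mathcal{F}_j\qquad\text{for every interval }I.
\end{equation}
In~\eqref{e:family}, choose the fractions $p_j/q_j\in\mathcal{F}_j$ independently and uniformly. Let $\nu_j$ be the law of $(x_j,z_j)\in\cD$. It is the average of the images of $\nu_{j+1}$ under the maps $F:\cD\to\cD$ given by \eqref{e:F} with $K=K_j$ and $p/q\in\mathcal{F}_j$.

A \emph{$j$-strip of width $\delta$} is a set of the form
\[
\{(x,z):|z+\kappa x-t|\le\delta\},\qquad t\in\RR,\quad\frac1{2K_j}\le\kappa\le1.
\]

\begin{lemma}\label{l:strip}
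Let $E\subset\cD$ have diameter at most $r$ and lie in a $j$-strip of width $\delta\le1/(100K_jL_j)$. The proportion of fractions in $\mathcal{F}_j$ for which $F(\cD)$ meets $E$ is at most
\[
C\min\{r+L_j^{-2},\,L_j^{-1}\}.
\]
For each such fraction, $F^{-1}(E)\subset\cD$ has diameter at most $C(K_jL_j)^2r$ and lies in a $(j{+}1)$-strip of width $3K_jL_j\delta$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Write $K=K_j$ and $L=L_j$. On $F(\cD)$ we have $|x-p/q|\le L^{-2}$ and $0\le z\le1/(KL)$. The bound on the diameter of $E$ thus confines $p/q$ to an interval of length $r+2L^{-2}$. The strip confines it to an interval of length $(2\delta+1/(KL))/\kappa+2L^{-2}\le C/L$. The first claim follows from~\eqref{e:farey}.

Let $(x,z)=F(x',z')$ and $(\bar x,\bar z)=F(\bar x',\bar z')$ be two points of~$E$, with denominators $D$ and~$\bar D$. From $1/D=p-qx$ we get $|D-\bar D|\le qD\bar Dr$. So the values of $x'-2z'$ at the two preimages differ by at most $D\bar Dr$. From $z'=1-zD$ and $q\bar z\le1$ we get $|z'-\bar z'|\le Dr+D\bar Dr$. Together with~\eqref{e:D}, this bounds the diameter.

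Finally, put $\tau=t-\kappa p/q$. By~\eqref{e:F},
\[
D\,(z+\kappa x-t)=1-z'-\kappa/q-\tau D=\text{const}-(1-2\tau q)z'-\tau q\,x'.
\]
On $F^{-1}(E)$, this expression has modulus at most $\delta D\le2L(K+3)\delta\le1/40$. Evaluating it at one point of $F^{-1}(E)$ gives $3/4\le\tau D\le5/4$. By~\eqref{e:D}, we get $1/(2K)\le\tau q\le2/K$. After division by $1-2\tau q\in[0.96,1]$, we see that $F^{-1}(E)$ lies in a $(j{+}1)$-strip of width~$3KL\delta$.
\end{proof}

\begin{proposition}\label{p:lower}
Every set of diameter $r$ has $\nu_0$-measure at most $r^{3/2-o(1)}$ as $r\to0$.
\end{proposition}

\begin{proof}
A set $E\subset\cD$ of diameter $r$ lies in a $0$-strip of width~$2r$. Put $\Pi_j=L_0\cdots L_{j-1}$ and $\Theta_j=C^jK_0\cdots K_{j-1}$, with $C$ large, and let
\[
r_j=r(\Theta_j\Pi_j)^2,\qquad\delta_j=2r\Theta_j\Pi_j.
\]
Let $j_1$ be the first index with $r_j>L_j^{-2}$, and let $j_2$ be the first index with $\delta_j>1/(100K_jL_j)$. The quantity $\log\Pi_j$ has order~$j^2$, whereas $\log(\Theta_jK_jL_j)=O(j\log j)$. Therefore
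\[
\Pi_{j_1}=r^{-1/2+o(1)},\qquad\Pi_{j_2}=r^{-1+o(1)},\qquad C^{j_2}=r^{o(1)}.
\]
In particular, $j_1<j_2$ for small~$r$.

We apply Lemma~\ref{l:strip} for $j=0,\dots,j_2-1$ in turn. Whatever the first $j$ fractions are, the corresponding preimage of $E$ has diameter at most $r_j$ and lies in a $j$-strip of width~$\delta_j$. The conditional probability that the next preimage is non-empty is thus at most $CL_j^{-2}$ if $j<j_1$, and at most $CL_j^{-1}$ if $j_1\le j<j_2$. Hence
\[
\nu_0(E)\le C^{j_2}\,\Pi_{j_1}^{-2}\,\frac{\Pi_{j_1}}{\Pi_{j_2}}=r^{3/2-o(1)}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Theorem~\ref{t:tame} and Proposition~\ref{p:upper} give $\dim_H\mathcal{E}\le3/2$.

Given~$U$, choose a word $W$ such that $\bu(\bi)\in U$ for all admissible $\bi$ with prefix~$W$. By Proposition~\ref{p:wm}, the frequency vectors of the random sequences considered above all lie in $\mathcal{W}\cap U$. They are the images of the points $(x_0,z_0)$ under a fixed projective map, which is bi-Lipschitz on~$\cD$. Proposition~\ref{p:lower} and the mass distribution principle give $\dim_H(\mathcal{W}\cap U)\ge3/2$. Since $\mathcal{W}\subset\mathcal{E}$, both equalities follow.

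It remains to show that $\dim_H\cG>3/2$. In~\eqref{e:family}, take $W$ empty and $K_j=100$ for all~$j$. Distinct choices of the first $m$ fractions give distinct words $i_0\cdots i_{n_m-1}$, because $v_j(p/q)$ begins and ends with $c_j$ and does not contain~$c_{j+1}$. Let $s_1\ge s_2$ be the two largest singular values of $M=M_{[0,n_m)}$. By \eqref{e:D} and~\eqref{e:q},
\[
s_1\le C\|\bq^{(n_m)}\|\le C\,103^m\,q_0\cdots q_{m-1}.
\]
The vector $\tr{M}\xi^*$ is orthogonal to~$\by_m$. By~\eqref{e:q}, the sine of its angle with $\bq^{(n_m)}=\tr{M}\one$ is bounded away from zero. Since $\xi^*$ is bounded, \eqref{e:cone} gives
\[
s_1s_2\ge C^{-1}\|\tr{M}\one\times\tr{M}\xi^*\|\ge C^{-1}s_1\,0.96^m.
\]
So there is an absolute constant $c>0$ with $\Phi^s(M)\ge c^m(q_0\cdots q_{m-1})^{1-2s}$ for $3/2\le s\le2$ and $m\ge1$. Consequently,
\[
\sum_{w\in\cA^*}\Phi^s(M_w)\ge\Big(c\sum_{p/q\in\mathcal{F}}q^{1-2s}\Big)^m\qquad\text{for all }m\ge1.
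\]
The inner sum diverges at $s=3/2$. Hence the expression in parentheses exceeds $1$ for some $s>3/2$, and the series on the left is infinite for this~$s$. Proposition~\ref{p:affinity} gives $\dim_H\cG\ge s>3/2$. \qed

\end{document}
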